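\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mc{O}}
\newcommand{\fW}{\mathfrak{W}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title{Higher Fano manifolds and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold of Picard number one that is covered by
lines. If $\ch_2(T_X)$ and $\ch_3(T_X)$ are positive, then $X$ is a
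weighted complete intersection. For every $k\geq 3$, this gives the
Tsen--Lang theorem for $k$-Fano varieties of this kind.
\end{abstract}

\maketitle

\section{Introduction} \label{sec-intro}

By the Tsen--Lang theorem, a hypersurface of degree $e$ in $\PP^n$ over
the function field of a complex $k$-fold has a rational point when
$e^k\leq n$, \cite{Lang}. For $k=1$ the inequality is the Fano
condition, and the theorem extends to all Fano manifolds, \cite{GHS}. In
general the inequality says that $\ch_k$ is positive. De Jong and Starr
began the study of this positivity for $k=2$, \cite{dJS}. We show that
for $k\geq 3$ it leads to a classification, and thereby to rational
points.

\begin{defn}
A complex Fano manifold $X$ of dimension $\geq k$ is \emph{$k$-Fano} if
$\ch_j(T_X)$ has positive degree on every $j$-dimensional subvariety,
for $1\leq j\leq k$.
\end{defn}

This is the convention of \cite{HF}; in \cite{dJS} only nefness is
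required. Let $X$ be a Fano manifold whose Picard group is generated by
an ample class $H$. A \emph{line} is a rational curve of $H$-degree $1$.
No assumption is made on the linear system $|H|$. Write
$R(X,H)=\bigoplus_j H^0(X,jH)$.

\begin{thm} \label{thm-main}
Let $X$ be a $3$-Fano manifold of Picard number one that is covered by
lines. Then the ring $R(X,H)$ is a complete intersection. Thus $X$ is a
complete intersection in a weighted projective space.
\end{thm}

\begin{thm} \label{thm-TL}
Let $K$ be the function field of a complex variety of dimension
$k\geq 3$. Let $X$ be a $K$-variety such that $X_{\overline K}$ is a
$k$-Fano manifold of Picard number one that is covered by lines. Then $X$
has a $K$-point if and only if the line bundle $H$ is defined over $K$.
\end{thm}

Picard number one and a covering family of lines is also the setting of
the theorem of de Jong, He and Starr on sections over surfaces,
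\cite{dJHS}. In this setting the theorems answer three problems of
\cite{HF}. Problem 1.1 there asks for a Tsen--Lang theorem modulo the
Brauer obstruction. Problem 1.6 asks for $3$-Fano manifolds other than
weighted complete intersections. Problem 1.8 asks whether one value of
$k$, independent of the dimension, forces a $k$-Fano manifold to be a
weighted complete intersection. Theorem~\ref{thm-main} was known for
homogeneous spaces and in index $\geq \dim X-2$, \cite{HF}. For rational
subvarieties of higher Fano manifolds, see \cite{dJS}, \cite{AC},
\cite{Su}.

The proof follows Araujo and Castravet \cite{AC} in passing to a
component $Y$ of the space of lines through a general point $x$. It is
polarized by the pullback $L$ of $\OO(1)$ under the tangent map
$Y\rightarrow \PP(T_xX)$. Doing this twice produces a projective
manifold with just enough positivity to split its normal bundle. The
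main difficulty is the way back to $X$. The system $|H|$ may have base
points. The tangent map need not be an immersion, and a priori its image
is degenerate and is one of several components. The following
proposition deals with all of this.

\begin{prop} \label{prop-rec}
Let $X$ be a Fano manifold of Picard number one, covered by lines, with
$\ch_2(T_X)$ nef. Let $d=\dim Y$. Assume one of the following.
\begin{enumerate}
\item[(a)] $(Y,L)\cong(\PP^d,\OO(1))$ and $d\geq 1$.
\item[(b)] $d\geq 3$, and $R(Y,L)$ is the quotient of a graded
polynomial ring having $h$ variables of degree $\geq 2$ by a regular
sequence of $r$ forms of degree $\geq 2$, with $2h+r\leq d-2$.
\end{enumerate}
Then $R(X,H)$ is a complete intersection. In case \textup{(b)} with
$h=0$, it has a presentation with $r$ relations of degree $\geq 2$ and
at most $r$ generators of degree $\geq 2$.
\end{prop}

For embedded manifolds, a statement of this type was proposed by Ionescu
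and Russo, who treated manifolds cut out by quadrics, \cite{IR2}.
Isotrivial structures of complete intersection type are studied in
\cite{FH}, \cite{Li}. Our method is to thicken the cone of lines through
$x$ to a formal scheme whose coordinate ring can be computed.

Section~\ref{sec-lines} contains three lemmas on lines.
Section~\ref{sec-prop} proves the proposition and Section~\ref{sec-pf}
proves the theorems. Section~\ref{sec-sharp} gives examples showing that
positivity cannot be weakened to nefness. Section~\ref{sec-spec} lists
what is left open.

\section{Pointed lines} \label{sec-lines}

In this section and the next, $X$ is a Fano manifold of dimension
$n\geq 2$ with $\Pic X=\ZZ H$, covered by lines, and $-K_X=(d+2)H$.

Denote by $\mc U$ the projective scheme of $1$-pointed stable maps of
genus $0$ and $H$-degree $1$. It carries a $\PP^1$-bundle $\pi$ with a
section $\sigma$ and a map $\ev$ to $X$. The marked point gives a map
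$\mc U\rightarrow X$, and we write $H$ also for the pullback of $H$.
Put $\psi=\sigma^*\Omega_\pi$ and
$\alpha_j=\pi_*\ev^*\ch_{j+1}(T_X)$. Then
\begin{equation} \label{eq-H2}
\pi_*\ev^*H^2=\psi+2H.
\end{equation}
In particular $\psi$ is ample on every fiber $\mc U_x$. Deformations
relative to $X$ are governed by
$$
\TT=\text{cone}\big(R\pi_*T_\pi(-\sigma)\rightarrow
R\pi_*\ev^*T_X(-\sigma)\big).
$$
This is a perfect complex of rank $d$ and amplitude $[0,1]$. The support
of $\mc H^1(\TT)$ is the set of non-free lines. Since
$c_1(T_\pi)=2\sigma+\pi^*\psi$, the class
$\text{td}(T_\pi)e^{-\sigma}$ is the pullback of $\psi/(1-e^{-\psi})$.
As in \cite[Proposition 1.3]{AC}, Grothendieck--Riemann--Roch gives, on
every family of pointed lines,
\begin{equation} \label{eq-GRR}
c_1(\TT)=\alpha_1+\frac d2\psi,\qquad
\ch_2(\TT)=\alpha_2+\frac12\alpha_1\psi+\frac{d-4}{12}\psi^2 .
\end{equation}

A \emph{covering family} is the normalization $U$ of an irreducible
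component of $\mc U$ that dominates $X$. Fix a dense open subset
$X_0\subset X$ such that the following hold for each $x\in X_0$.
\begin{itemize}
\item Every line through $x$ is free. So $\mc U_x$ is smooth of
dimension $d$, with tangent bundle $\TT$.
\item The tangent map $\mc U_x\rightarrow \PP(T_xX)$ is a finite
morphism, and $\OO(1)$ pulls back to $\psi$, \cite{Keb}.
\item A general line in each component of $\mc U_x$ is \emph{standard}:
it is immersed, with normal bundle $\OO(1)^d\oplus\OO^{n-1-d}$,
\cite[IV.2.9]{K}. The tangent map is an immersion at every standard
line.
\item For each covering family, the chains of its lines that start at
$x$ and have their nodes in $X_0$ cover a dense subset of $X$,
\cite[IV.4.14]{K}.
\end{itemize}

Let $U\rightarrow X'\rightarrow X$ be the Stein factorization of a
covering family. At a free line $U\rightarrow X$ is smooth, so
$X'\rightarrow X$ has a local section through the image point. As $X'$
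is normal, $X'\rightarrow X$ is \'etale there. Let $B\rightarrow X'$ be
a nonconstant map from a smooth projective curve whose image in $X$
meets $X_0$. Denote by $U_B$ the normalization of the component of
$B\times_{X'}U$ dominating $B$.

\begin{lem} \label{lem-rel}
\textup{(i)} The class $\alpha_1+\frac d2\psi$ is not ample on $U_B$. In
particular, if $X$ is $2$-Fano then $d\geq 1$.

\textup{(ii)} Assume that $\ch_2(T_X)$ is nef, that $d\geq 1$, and that
$B$ meets the non-\'etale locus of $X'\rightarrow X$. Then $\psi$ is not
nef on $U_B$.
\end{lem}

\begin{proof}
After a finite base change, the fibers of $U_B\rightarrow B$ are
generically reduced. The Kodaira--Spencer map
$T_{U_B/B}\rightarrow \mc H^0(\TT)$ is an isomorphism on the general
fiber. Each component of a fiber is finite over some $\mc U_x$, so it is
generically immersed there. Hence the Kodaira--Spencer map is an
isomorphism at its generic point too. Therefore
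$$
c_1(\TT)=-(K_{U_B/B}+\Delta),
$$
where $\Delta$ is the divisor of the torsion sheaf $\mc H^1(\TT)$. It is
effective and vertical. By \cite[Theorem 3.1]{ADK}, a divisor
$-(K_{U_B/B}+\Delta)$ with $\Delta$ effective is never ample if the pair
is log canonical over the generic point of $B$. This proves the first
assertion. If $d=0$ it says that $\alpha_1\cdot B\leq 0$. When the image
of $B$ is not a line, the lines over $B$ sweep out a surface, so $X$ is
not $2$-Fano.

In (ii), all lines in some fiber $F$ are non-free, so $\Delta-F$ is
effective. If $\psi$ were nef, then
$-(K_{U_B/B}+\Delta-F)=\alpha_1+\frac d2\psi+F$ would be ample,
contradicting the same theorem.
\end{proof}

Let $R$ be a positively graded complete intersection, with generators of
degrees $a_i$ and relations of degrees $e_j$. Its \emph{index} is
$\sum a_i-\sum e_j$. Let $w\in\Proj R$, with a lift
$\hat w\in\Spec R$. Denote by $M_w$ the scheme of graded homomorphisms
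$R\rightarrow\CC[u,v]$ whose value at $(1,0)$ is $\hat w$. It is cut out
by $\sum e_j$ equations in an affine space of dimension $\sum a_i$.
Scaling $v$ makes it a cone.

\begin{lem} \label{lem-leaf}
Assume that $\ch_2(T_X)$ is nef and $d\geq 1$. Let $R$ be a normal
graded complete intersection of index $d+2$, and let $W=\Proj R$. Let
$f:W\rightarrow X$ be a finite unramified morphism with trivial conormal
bundle, such that $f^*H=\OO(1)$ and $f(W)$ meets $X_0$. Then $f$ is an
isomorphism.
\end{lem}

\begin{proof}
Let $f(w)\in X_0$. A point of $M_w$ defines a map
$\PP^1\rightarrow W$ of degree $0$ or $1$. The constant maps form a line
in $M_w$. Every component of $M_w$ has dimension $\geq d+2\geq 3$, and
by Grothendieck's connectedness theorem the complement of this line is
connected. So the lines of $W$ through $w$ form a connected projective
scheme of dimension $\geq d$, finite over $\mc U_{f(w)}$. Its image is
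therefore a single connected component $Y_w$ of $\mc U_{f(w)}$.

Choose such a line $\ell$. It is free in $X$. Let
$U\rightarrow X'\rightarrow X$ belong to the covering family containing
it. We claim that $X'=X$. If not, then $X'\rightarrow X$ is branched
along a divisor, as $X$ is simply connected. This divisor meets $\ell$.
Let $B$ be the normalization of a component of $\ell\times_XX'$ through
a non-\'etale point. By Lemma~\ref{lem-rel}, there is a smooth curve
$\Gamma\rightarrow U_B$ with $\psi\cdot\Gamma<0$. It dominates $B$. In
the corresponding $\PP^1$-bundle $S\rightarrow\Gamma$, the marked
section has positive self-intersection. Call this section $\Gamma$ as
well. It lifts to $W$, through $\ell$.

Formally along this lift, $S\times_XW$ is a closed subscheme of $S$. Its
ideal $J$ is contained in $I_\Gamma$, and $J/J^2$ is globally generated.
All the line bundles $I_\Gamma^j/I_\Gamma^{j+1}$ with $j\geq1$ are
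negative, so $J=0$. Thus a component of $S\times_XW$, with normalization
$S'$, is \'etale over $S$ along the lift of $\Gamma$. The preimage of
$\Gamma$ in $S'$ is nef and big, hence connected, so it equals that
lift. It follows that $S'=S$, i.e., $S$ lifts to $W$. So for general
$w'\in\ell$, each point of $B$ over $w'$ corresponds to the component
$Y_{w'}$, which contains $\ell$. Then $B\rightarrow X'$ factors through
$\ell\rightarrow U\rightarrow X'$. Since $\ell$ is free, $B$ misses the
non-\'etale locus. This contradiction proves the claim.

Thus $U$ has connected fibers over $X$. Suppose a line of $U$ lifts to
$W$, and $w'$ is a point of the lift over $X_0$. Then $Y_{w'}$ is the
whole fiber of $U$, so every line of $U$ through $f(w')$ lifts through
$w'$. Hence the chains starting at $f(w)$ stay in $f(W)$, and $f$ is
surjective. So $f$ is \'etale, and therefore an isomorphism.
\end{proof}

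\begin{lem} \label{lem-ver}
If $X$ is $3$-Fano and $x\in X_0$, then no component of
$(\mc U_x,\psi)$ is isomorphic to $(\PP^d,\OO(2))$ or $(\PP^1,\OO(3))$.
\end{lem}

\begin{proof}
Suppose $(\PP^d,\OO(j))$ is such a component, and let $\ell$ be a
standard line in it. Moving the marked point gives a map
$\ell\rightarrow U$. So we obtain $U_\ell\rightarrow\ell$, with general
fiber $\PP^d$ and a section $E$. Along $E$ the map is smooth, and
$\TT|_E=\OO(-1)^d$. Choose a summand $\OO(-1)$. In each general fiber
take the line through the point of $E$ in this direction. Let
$\Sigma\rightarrow\ell$ be the normalization of the closure of the union
of these lines.

We claim that all fibers of $\Sigma$ are integral, and that
$\Sigma\rightarrow U_\ell$ is an immersion along $E$. If $j=3$, then
$\Sigma=U_\ell$, and $\alpha_1$ has degree $\frac12$ on a fiber by
\eqref{eq-GRR}. It has degree $\geq\frac12$ on each component, which
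proves the claim.

Let $j=2$, and let $y$ be any point of $\ell$. No curve in $\mc U_y$
through $[\ell]$ has $\psi$-degree $1$. Indeed, the tangent map would be
nonconstant on it, so it would be rational. Its lines would give a map
$\PP^2\rightarrow X$ that pulls $H$ back to $\OO(1)$ and sends a line
onto $\ell$. The pencil through a general point of this line would be a
curve of degree $1$ in $(\PP^d,\OO(2))$, which is absurd. So the fiber
$\Sigma_y$ is integral, hence is $\PP^1$, and it maps birationally onto
its image in $\mc U_y$. If this map were ramified at $E$, the tangent
map on $\Sigma_y$ would be a double cover of a line ramified there. As
the tangent map of $\mc U_y$ is an immersion at $[\ell]$, this
contradicts birationality. The claim follows.

Thus $\Sigma$ is a $\PP^1$-bundle and $E^2=-1$. Let $F$ be a fiber.
Since $\psi\cdot E=-2$ and $\alpha_1\cdot E=0$, we have
$$
\psi=j(E+F)-2F,\qquad \alpha_1=\big(d+1-\tfrac{jd}2\big)(E+F).
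$$
The non-free locus misses $E$ and the general fiber. So
$\mc H^1(\TT|_\Sigma)$ has finite length, and it contributes
nonpositively to $\ch_2(\TT)$. The sheaf $\mc H^0(\TT|_\Sigma)$ is
locally free. It contains $T_{\Sigma/\ell}=\OO(2E+F)$, whose square is
$0$. The quotient is torsion free, has first Chern class $(d-1)E$, and
restricts to $\OO(1)^{d-1}$ on a general fiber. Bogomolov's inequality
for this quotient gives $\ch_2(\TT)\cdot\Sigma\leq-\frac{d-1}2$. By
\eqref{eq-GRR},
$$
\alpha_2\cdot\Sigma\leq-\frac{d+5}6\quad(j=2),\qquad
\alpha_2\cdot\Sigma\leq-1\quad(j=3).
$$
But $\alpha_2\cdot\Sigma$ is the degree of $\ch_3(T_X)$ on an effective
cycle.
\end{proof}

\section{Proof of the proposition} \label{sec-prop}

The aim is to construct a morphism as in Lemma~\ref{lem-leaf}. Let
$x\in X_0$ and $A=R(Y,L)$.

\subsection*{The cone of lines}
Since $H^1(Y,L)=0$, the universal line over $Y$ is
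$P=\PP(\OO\oplus L)$. Contracting $\sigma$ gives the cone
$C=\Proj A[s]$, where $\deg s=1$. There is a finite map
$\nu:C\rightarrow X$ with $\nu^*H=\OO(1)$. Let $C^\circ=P-\sigma$ be the
complement of the vertex.

The differential $T_P(-\log\sigma)\rightarrow\ev^*T_X(-\sigma)$ becomes
an isomorphism after applying $R\pi_*$, because $T_Y=\TT|_Y$. So its
cone has the form $\pi^*Q\otimes\OO(-\sigma)$ for a complex $Q$ on $Y$.
Restricting to $\sigma$ gives
$$
Q=\text{cone}(\mc A\otimes L^{-1}\rightarrow T_xX\otimes\OO_Y),
$$
where $\mc A$ is the Atiyah algebra of $L$. The normal complex of
$C^\circ\rightarrow X$ is $\pi^*Q$.

In case (a), $\mc A\otimes L^{-1}$ is trivial, and the map to
$T_xX\otimes\OO_Y$ is the linear injection defining the tangent map. So
$\nu:\PP^{d+1}\rightarrow X$ is an immersion. Its normal bundle is
trivial away from the vertex, hence trivial. Lemma~\ref{lem-leaf} gives
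$X\cong\PP^{d+1}$.

From now on assume (b). Let $a_i$ and $e_1,\dots,e_r$ be the degrees of
the generators and relations of $A$. Since $A$ is Cohen--Macaulay and
$d\geq 3$,
\begin{equation} \label{eq-van}
H^0(C^\circ,\OO(a))=A[s]_a,\qquad
H^1(C^\circ,\OO(a))=H^2(C^\circ,\OO(a))=0
\end{equation}
for all $a\in\ZZ$. The bundle $\mc A^\vee$ is the cokernel of the
Jacobian map $\bigoplus L^{-e_j}\rightarrow\bigoplus L^{-a_i}$. The map
$T_xX^\vee\otimes\OO\rightarrow\mc A^\vee\otimes L$ lifts to
$\bigoplus L^{1-a_i}$. After cancelling trivial summands, the cotangent
complex of $C^\circ\rightarrow X$ becomes $[F^0\rightarrow F^1]$, in
degrees $-1$ and $0$, with
$$
F^0=\OO^p\oplus\bigoplus_{j=1}^r\OO(1-e_j),\qquad
F^1=\OO^t\oplus\bigoplus_{a_i\geq 2}\OO(1-a_i).
$$
The differential vanishes on $\OO^p$, and $p+r-t-h=n-d-1$.

\subsection*{A formal thickening}
We construct a formal scheme $\fW\supset C^\circ$ over $X$ that is
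\'etale locally the completion of a smooth $X$-scheme along $C^\circ$,
with conormal complex $F^0\rightarrow F^1$.

The projection $[F^0\rightarrow F^1]\rightarrow F^0[1]$ classifies a
square-zero extension $C_1$ of $C^\circ$ by $F^0$ over $X$. It satisfies
$\Omega_{C_1/X}|_{C^\circ}=F^1$. Functions whose differentials form a
basis of $F^1$ embed $C_1$, \'etale locally, in a smooth $X$-scheme. By
comparing ranks, $C_1$ is the first infinitesimal neighborhood of
$C^\circ$ there. Suppose that $C_j$ has been constructed, and is locally
such a $j$-th neighborhood. Extensions to order $j+1$ exist locally. By
the lifting property of smooth morphisms, any two are locally isomorphic
over $X$. Their automorphisms fixing $C_j$ form the sheaf
$\mc{H}om(F^1,\text{Sym}^{j+1}F^0)$. The obstruction to gluing lies in
$H^2$ of this sheaf, which is $0$ by \eqref{eq-van}. This gives $\fW$.

By \eqref{eq-van}, the basis of $\OO^p\subset F^0$ lifts to functions
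$z_1,\dots,z_p$ on $\fW$. Let $\fW_0$ and $\fW_1$ be defined by the
ideals $(z)$ and $(z)^2$. The relative differentials $dz_i$ vanish on
$C^\circ$. They vanish on all of $\fW_0$, because the higher graded
pieces of $\Omega_{\fW/X}|_{\fW_0}$ are sums of negative line bundles.
So $\Omega_{\fW_0/X}$ is locally free, and it restricts to $F^1$.

Let $\OO(1)$ be the pullback of $H$, and set
$\widetilde R=\bigoplus_aH^0(\fW_0,\OO(a))$. The remaining summands of
$F^0$ lift to elements $T_j\in\widetilde R$ of degree $e_j-1$. By
\eqref{eq-van}, the graded ring of $\widetilde R$ for the order of
vanishing along $C^\circ$ is $A[s][T_1,\dots,T_r]$. This filtration is
finite in each degree. So $\widetilde R$ is a domain, and the $T_j$ form
a regular sequence with quotient $A[s]$. Hence $\widetilde R$ is a
complete intersection, with generators of degrees $a_i$, $1$, $e_j-1$
and relations of degrees $e_j$. At most $h+r$ generators have degree
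$\geq 2$. The completion of $\Proj\widetilde R$ along $C^\circ$ is
$\fW_0$. The homomorphism $R(X,H)\rightarrow\widetilde R$ defines a
rational map $\tilde f:\Proj\widetilde R\dashrightarrow X$, which is
regular along $C$ and extends $\nu$.

\subsection*{A slice}
Since $\OO(1)$ comes from $X$, each $g\in\widetilde R_a$ has a relative
differential $dg\in H^0(C^\circ,F^1(a))$. The differentials of the
generators generate $F^1$. Fix $b\geq 1$, and let $F^1_b$ be the sum of
the summands $\OO(-b)$ of $F^1$. We claim that the map
$\widetilde R_b\rightarrow H^0(F^1_b(b))$ is surjective. Otherwise some
projection $\lambda:F^1\rightarrow\OO(-b)$ kills $dg$ for every $g$ of
degree $\leq b$. The generators of degree $>b$ then give at most
$h+r\leq d$ forms $\lambda(dg)$ of positive degree with no common zero
on $C^\circ$. This is impossible, since $\dim C=d+1$.

So there are forms $y_1,\dots,y_h\in\widetilde R$, of degrees $a_i-1$
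for the $a_i\geq 2$, whose differentials span a complement to $\OO^t$ in
$F^1$. Set
$$
R=\widetilde R/(y_1,\dots,y_h),\qquad W=\Proj R,\qquad
V=\{s=T_1=\dots=T_r=0\}\subset W .
$$
Then $V\subset C^\circ$ and $\dim V\geq d-h$. Along $V$, the scheme $W$
is smooth of dimension $d+1+r-h$. The induced map $f:W\dashrightarrow X$
is regular near $V$. There $\Omega_{W/X}$ is locally free, and
$\Omega_{W/X}|_V\cong\OO^t$.

A closed subset of $W$ that misses $V$ has dimension $\leq r$. So every
component of $W$ meets $V$, and $R$ is a complete intersection. Its
singular locus has codimension $\geq d+1-h\geq 3$, so $R$ is a normal
domain. Since $A$ has $d+1+r$ generators, the index of $R$ is
$$
\sum a_i+1+\sum(e_j-1)-\sum e_j-\sum(a_i-1)=d+2 .
$$

\subsection*{There are no base points}
First, the differentials of the linear forms generate $\Omega_{W/X}$ at
some point of $V$. This is clear if $t=0$. If $t>0$, their common zero
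locus in $V\times\PP^{t-1}$ misses an intersection of at most $h+r$
ample divisors, given by the other generators. So it has dimension
$<h+r\leq\dim V$, and does not surject onto $V$. It follows that the map
\begin{equation} \label{eq-gf}
\Spec R\rightarrow R_1^\vee\times\Spec R(X,H)
\end{equation}
is generically finite.

Let $w\in W$ be general. Consider the equivariant map
$\epsilon:M_w\rightarrow\Spec R$ given by evaluation at $(0,1)$. Suppose
$\epsilon(\mu)=0$. Then $\mu$ sends linear forms to multiples of $u$.
The induced map $\PP^1\rightarrow X$ has degree $<1$, so $\mu$ also
sends $R(X,H)_j$ to multiples of $u^j$. Thus the curve
$v\mapsto\mu(1,v)$ lies in a fiber of \eqref{eq-gf}, and it is constant.
So $\mu$ is the vertex of $M_w$, and $\epsilon$ is finite. After a
substitution $u\mapsto u+\lambda v$, the same argument shows that every
nonconstant element of $M_w$ is free of base points.

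The cone $\epsilon^{-1}\{s=T_1=\dots=T_r=0\}$ has dimension
$\geq d+1-r\geq 2$. So there is a complete curve $\Gamma$ of
$2$-pointed maps $\PP^1\rightarrow W$ of degree $1$, in which the first
point maps to $w$ and the second moves in $V$. In the ruled surface over
$\Gamma$ the two sections are disjoint, and the first is contracted.
Hence $\OO(1)$ is numerically the second section, and the cotangent
class at the second point satisfies
$$
\psi_2\cdot\Gamma=-\deg\ev_2^*\OO(1)<0 .
$$

Suppose that $w_0\in W$ is a common zero of all forms of positive degree
from $R(X,H)$. Specialize $w$ to $w_0$. In the proper stack of
$2$-pointed stable maps to $W$, the curve $\Gamma$ specializes to an
effective cycle. One of its components $\Gamma_0$ has
$\psi_2\cdot\Gamma_0<0$. Along $\Gamma_0$ the first point maps to $w_0$
and the second to $V$. Let $D$ be the component of the generic curve
that contains the second point.

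If $D$ is contracted in $W$, then $\psi_2$ is pulled back from a moduli
space of stable pointed rational curves, where it is nef. This is a
contradiction. Otherwise, either $D$ has degree $<1$ in $W$, or it is
the only noncontracted component and its image contains $w_0$. In both
cases the induced map $D\rightarrow X$ has $H$-degree $<1$, so it is
constant. The first nonvanishing derivative of $D\rightarrow W$ at the
second point then lies in the kernel of $df$. This kernel is a trivial
bundle on $V$. So a positive power of $\psi_2$ has a nonzero section on
$\Gamma_0$, again a contradiction.

Therefore $f$ is a finite morphism with $f^*H=\OO(1)$. Consequently
$t=0$ and $\dim W=n-p$.

\subsection*{Conclusion}
By \eqref{eq-van}, the ring $\bigoplus_aH^0(\fW_1,\OO(a))$ is a flat
deformation of $\widetilde R$ over $\CC[z]/(z)^2$. Lifting the $y_i$
gives a flat deformation $W_1$ of $W$, and $f$ extends to $W_1$. There
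is an exact sequence
$$
0\rightarrow\OO_W^p\rightarrow\Omega_{W_1}|_W\rightarrow\Omega_W
\rightarrow 0 .
$$
The sheaf $\Omega_W$ is reflexive, because $W$ is a local complete
intersection that is smooth in codimension $2$. So the middle term is
reflexive too. The map $f^*\Omega_X\rightarrow\Omega_{W_1}|_W$ is an
isomorphism along $V$, hence in codimension $2$, hence everywhere. Thus
$W_1\rightarrow X$ is unramified. The conormal bundle of
$W\rightarrow X$ has rank $p$ and surjects onto $\OO_W^p$, so it is
trivial.

Finally, the generic rank of $\tilde f$ is $d+1+r-h=\dim W$. So the
closure of its image is $f(W)$, which therefore contains $x$. By
Lemma~\ref{lem-leaf}, $f$ is an isomorphism, and $R(X,H)=R$. If $h=0$
then $R=\widetilde R$, which has the stated presentation. This proves
Proposition~\ref{prop-rec}. \qed

\section{Proof of the theorems} \label{sec-pf}

The first lemma extends a case of Le Potier's vanishing theorem to
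normal varieties. In this section, projectivizations of vector bundles
parametrize quotient lines.

\begin{lem} \label{lem-H1}
Let $V$ be a normal projective variety and $E$ an ample bundle of rank
$<\dim V$. Then $H^1(V,E^\vee)=0$.
\end{lem}

\begin{proof}
A class defines an extension $0\rightarrow\OO\rightarrow G\rightarrow
E\rightarrow 0$ and an affine bundle $P=\PP(G)-\PP(E)$ over $V$. The
divisor $\PP(E)$ has ample normal bundle, so it is semiample. It defines
a proper map from $P$ onto an affine variety, which is an isomorphism
away from finitely many fibers. That variety has no rational cohomology
in degrees $>\dim P$. But $2\dim V>\dim P$ and
$H^{2\dim V}(P,\mathbb Q)\neq 0$. So some fiber has dimension $\dim V$.
It is finite over $V$, and the class vanishes on it. Taking the trace
shows that the class is $0$.
\end{proof}

The next lemma is a case of Hartshorne's conjecture. Splitting a bundle
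by Mori theory on its projectivization is an idea found in \cite{APW}.
Extremal rays are used to prove ampleness of the twisted normal bundle
in \cite{Deg}. The last paragraph of the proof is a case of Faltings's
criterion, \cite{Fal}.

\begin{lem} \label{lem-ci}
Let $Z\subset\PP^{m+q}$ be smooth and nondegenerate of dimension $m$,
with $\Pic Z=\ZZ\OO(1)$ and $-K_Z=\OO(m+1-k)$. Assume that $k\geq 1$,
$q\leq 2k-1$ and $m+q\geq 6k-2$. Then $Z$ is a complete intersection,
$q\leq k$, and $m\geq 5k-2$.
\end{lem}

\begin{proof}
We may assume $q\geq 2$. Since $m\geq 4k-1$, the manifold $Z$ is covered
by lines. Those through a general point sweep out a cone of dimension
$m-k$. Let $M=\OO(1)$ and let $N$ be the normal bundle. Then $N(-1)$ is
globally generated, with first Chern class $kM$. Recall that every
nontrivial fiber of the contraction of an extremal ray of length $l$ has
dimension $\geq l-1$, \cite{Wi}.

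Write $\xi$ for the tautological class on a projective bundle. On
$\PP(N)$ we have $-K=q(\xi-M)+(m+1-2k)M$. If $N(-1)$ is not ample, some
hyperplane is therefore tangent to $Z$ along a set of dimension
$\geq m-2k\geq 4k-2-q\geq q$. Zak's theorem on tangencies bounds this
dimension by $q-1$, \cite[I.1.8]{Zak}. So $N(-1)$ is ample. Restricting
to a line gives $q\leq k$, and hence $m\geq 5k-2\geq 4k$.

Let $E$ be a direct summand of $N$ of rank $q'\geq 2$. We show that $E$
has a summand of rank one. Let $e>1$ be the number for which $\xi-eM$ is
nef but not ample on $\PP(E)$. Then
$$
-K_{\PP(E)}=q'(\xi-eM)+l'M,\qquad l'\geq m+1-2k+q'(e-1).
$$
So $\xi-eM$ defines an extremal contraction. Its fibers are finite over
$Z$, so its length is $\leq m+1<2l'$. A curve realizing the length thus
has $M$-degree $1$. Hence $e$ is an integer $\geq 2$, and a nontrivial
fiber $\Phi$ has dimension $\geq m-2k+q'$.

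We claim that $\Phi$ surjects onto $Z$. If not, let $y\in Z$ be a
general point. The image of $\Phi$ meets the cone of lines through $y$,
because their dimensions add up to at least $m+q$. As $Z$ is smooth, the
intersection has dimension $\geq m-3k+q'\geq q'$. Let $V$ be the
normalization of a subvariety of $\Phi$ that dominates a component of
this intersection. Let $C$ be the normal projective cone over $(V,M)$.
Joining to $y$ gives a finite map $C\rightarrow Z$, and $V\subset C$ is
a Cartier divisor in $|M|$.

The class $\xi-eM$ is trivial on $\Phi$, so $E(-e)^\vee$ has a nonzero
section on $V$. By Lemma~\ref{lem-H1}, $H^1(C,E(1-e)^\vee)=0$, so the
section extends to $C$. A nonzero section of the dual of a nef bundle
vanishes nowhere. Thus $C$ lifts to a contracted subvariety of $\PP(E)$
that meets $\Phi$. It lies in $\Phi$, and its image contains $y$. This
contradiction proves the claim.

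So $E(-e)^\vee$ has nonzero sections on a finite Galois cover of $Z$.
They span a trivial, Galois invariant subbundle. It descends to a
numerically flat subbundle on $Z$, which is trivial because $Z$ is
simply connected, \cite{DPS}. This gives an exact sequence
$$
0\rightarrow E'\rightarrow E(-e)\rightarrow\OO\rightarrow 0 .
$$
The bundle $E'$ is a quotient of $\bigwedge^2(E(-e))$, so it is nef.
Also $-K_Z-c_1(E')$ is ample. Griffiths's vanishing theorem gives
$H^1(Z,E')=0$, so the sequence splits.

By induction $N\cong\bigoplus\OO(e_i)$. Since $H^1(Z,\OO(a))=0$ for all
$a$, the generators of $N^\vee$ lift to the formal neighborhood of $Z$.
By \cite{HM} the lifts are forms on $\PP^{m+q}$. These $q$ forms define
$Z$ near $Z$. Their zero scheme is connected, so it equals $Z$.
\end{proof}

We also need three known facts. In the first two, $Z\subset\PP^N$ is
smooth, nondegenerate and nonlinear of dimension $m$, with secant defect
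$\delta=2m+1-\dim\text{Sec}(Z)$.
\begin{enumerate}
\item[(F1)] If $\Pic Z=\ZZ\OO(1)$ and $-K_Z=\OO(j)$ with $j>2m/3$, then
two general points lie on a conic in $Z$, \cite[Theorem 3.14]{HK}.
Whenever $-K_Z=\OO(j)$ and such conics exist, $\delta\geq 2j-m$,
\cite[Proposition 3.2]{IR1}.
\item[(F2)] If $\delta>0$ and $b=\lfloor m/\delta\rfloor$, then
$N+1\leq(b+1)(m+1)-\binom{b+1}2\delta$, \cite[V.2.3]{Zak}; see also
\cite{Fan}.
\item[(F3)] Consider a covering family of lines on a Fano manifold of
Picard number one. Suppose its tangent directions at a general point
form a smooth irreducible variety of dimension $m$ whose linear span has
dimension $\leq 2m$. Then they span the tangent space. This is due to
Hwang and Mok, who show that the span is an integrable distribution;
see \cite[\S2]{Hw}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $Y$ be a component of $\mc U_x$ for general $x$, and let
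$L=\psi|_Y$. By Lemma~\ref{lem-rel}, $d\geq 1$. By
\cite[Theorem 1.4]{AC}, $Y$ is a Fano manifold of Picard number one, and
it is $2$-Fano if $d\geq 2$. Write $\alpha_1|_Y=\frac c2L$ with $c>0$,
so that $-K_Y=\frac{c+d}2L$.

Suppose a minimal covering rational curve on $Y$ has $L$-degree
$\geq 2$. Then its anticanonical degree is $>d$, so $Y\cong\PP^d$ by
\cite{CMSB}. The formula for $-K_Y$ leaves only the two polarizations
excluded by Lemma~\ref{lem-ver}. Thus $\Pic Y=\ZZ L$, the manifold $Y$
is covered by lines, and $c$ is an integer. If $Y\cong\PP^d$,
Proposition~\ref{prop-rec}(a) applies. So assume $Y\not\cong\PP^d$.

Let $Z$ be a component of the space of lines on $Y$ through a general
point $y$. Denote its dimension by $m$ and its polarization by $M$. Then
$m\geq 1$ by Lemma~\ref{lem-rel}, and $d=2m+4-c$. By \eqref{eq-GRR},
$$
\ch_2(T_Y)=\alpha_2|_Y+\frac{m+c}6L^2 .
$$
Apply Section~\ref{sec-lines} to $Y$, marking its objects with a prime.
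By \eqref{eq-H2} and \eqref{eq-GRR},
\begin{equation} \label{eq-c1}
c_1(\TT')=\beta+\frac{4m+c}6\psi'+\frac{m+c}3L,\qquad
\beta=\pi'_*(\ev')^*(\alpha_2|_Y).
\end{equation}
Since $\ch_3(T_X)$ is positive, $\beta$ is nef, and it is positive on
every curve in $Z$.

The bundle $L$ is ample and globally generated. So it defines a finite
map from $Y$ to projective space, which is an immersion at $y$ and sends
lines isomorphically to lines. Hence every line through $y$ is standard
and is determined by its tangent direction. In other words, $\mc U'_y$
is embedded in $\PP(T_yY)=\PP^{d-1}$.

\smallskip
\emph{Step 1: $Z$ is the whole fiber of its covering family.}
Distinct components of $\mc U'_y$ are disjoint. If $c\geq 3$ then
$2m\geq d-1$, so there is only one. Let $c\leq 2$, and put
$\mu=(m+2)/d>\frac12$.

Suppose that $T_Y$ is semistable. By the Mehta--Ramanathan theorem it
remains semistable on a general complete intersection curve. Let $B$ lie
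over that curve. On a curve in $U'_B$ dominating $B$, the line bundle
$(\psi')^{-1}$ maps nontrivially to the pullback of $T_Y$. So
$\psi'+\mu L$ is nef on $U'_B$. Now
$$
\frac{m+c}3-\frac{4m+c}6\mu=\frac{c(m+6-2c)}{6d}>0 .
$$
Thus \eqref{eq-c1} is ample on $U'_B$, contradicting
Lemma~\ref{lem-rel}.

So $T_Y$ is unstable, and we can argue as in \cite[\S2]{Hw}. The maximal
destabilizing subsheaf $\mc G$ has rank $g<d$ and degree $>g/2$ on
lines. It is a foliation, since its slope is positive. Chains of lines
of the family are dense, so a general line $\ell$ of the family is not
tangent to $\mc G$. Hence $\mc G|_\ell$ injects into the normal bundle
of $\ell$, and it has $u>g/2$ summands $\OO(1)$. These lie in the ample
part of $T_Y|_\ell$. The fiber of the ample part at $y$ is the affine
tangent space of $\mc U'_y$ at $[\ell]$. So on every component of the
fiber of the family, the projection from $\PP(\mc G_y)=\PP^{g-1}$ has
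fibers of dimension $\geq u$. Every component therefore meets
$\PP^{g-1}$ in dimension $\geq u-1\geq\frac{g-1}2$. Any two components
would intersect, so there is only one.

\smallskip
\emph{Step 2: $Z$ is a complete intersection in $\PP^{d-1}$.}
By \eqref{eq-c1}, the class $-K_Z-\frac{4m+c}6M$ is positive on curves.
By \cite[Theorem 1.4]{AC}, applied to $Y$, there are three
possibilities. Either $Z$ has Picard number one, or
$(Z,M)\cong(\PP^{m/2}\times\PP^{m/2},\OO(1,1))$, or $m\geq 3$ is odd and
$Z$ contains a curve of $M$-degree $1$ and anticanonical degree
$\frac{m+1}2$. The last contradicts the positivity just noted. So
$-K_Z=jM$ with $j>\frac{4m+c}6$. If $Z$ has Picard number one and $M$
does not generate $\Pic Z$, then $2j\leq m+1$, which forces $Z$ to be a
conic. In all cases $k=m+1-j$ is a nonnegative integer, and
$$
6k\leq 2m+5-c=d+1\leq 2m+4 .
$$

Let $N$ be the dimension of the span of $Z$. If $k=0$, then $Z$ is
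linear, and (F3) gives $m=d-1$. Then $Y\cong\PP^d$, which was excluded.
So $k\geq 1$. Two general points of $Z$ lie on a conic: this is clear
for the conic and for the product, and otherwise it follows from (F1).
Hence $\delta\geq m+2-2k>m/3$. By (F2),
$$
N\leq\max(m+2k-1,\;6k-4)\leq 2m .
$$
By Step 1 and (F3), $N=d-1\geq 6k-2$. So the first term gives the
maximum, and $q=N-m$ satisfies $q\leq 2k-1$ and $m+q\geq 6k-2$. In
particular $m\geq 4k-1$, which excludes the conic and the product. By
Lemma~\ref{lem-ci}, $Z$ is a complete intersection of $q\leq k$
hypersurfaces of degree $\geq 2$, and $m\geq 5k-2$.

\smallskip
\emph{Step 3: return to $X$.}
We have $m\geq 3$ and $q\leq m-2$. So Proposition~\ref{prop-rec}(b)
applies to $Y$, with $h=0$ and $r=q$. Thus $R(Y,L)$ is a complete
intersection with $q$ relations of degree $\geq 2$ and $h\leq q$
generators of degree $\geq 2$. Now $2h+q\leq 3k\leq 6k-3\leq d-2$. So
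Proposition~\ref{prop-rec}(b) applies to $X$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-TL}]
If $X$ has a $K$-point, then every Galois invariant class in
$\Pic X_{\overline K}$ comes from a line bundle on $X$.

Conversely, let $H$ be defined over $K$. The field $\overline K$ is
isomorphic to $\CC$. By Theorem~\ref{thm-main}, the $K$-algebra $R(X,H)$
is a complete intersection, say with generators $x_i$ of degrees $a_i$
and relations $F_j$ of degrees $e_j$. Its punctured spectrum is a
$\mathbb G_m$-torsor over $X$. So the Euler and normal sequences give
\begin{equation} \label{eq-ch}
\ch_k(T_X)=\frac1{k!}\Big(\sum a_i^k-\sum e_j^k\Big)H^k .
\end{equation}
Hence $\sum a_i^k>\sum e_j^k$.

What remains is the count of Tsen and Lang. Write $K=\CC(B)$ with $B$
smooth and projective. Choose an ample divisor $D$ such that all
coefficients of the $F_j$ lie in $H^0(B,D)$. If $x_i\in H^0(B,a_iND)$,
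then $F_j(x)\in H^0(B,(e_jN+1)D)$. For $N\gg 0$, Riemann--Roch shows
that the system $F_j(x)=0$ has more unknowns than equations over $\CC$.
It has the solution $0$, so it has a nonzero solution. This is a
$K$-point of $X$.
\end{proof}

\section{Positivity cannot be weakened} \label{sec-sharp}

By \eqref{eq-ch}, a manifold as in Theorem~\ref{thm-main}, of dimension
$\geq k$, is $k$-Fano exactly when $\sum a_i^l>\sum e_j^l$ for
$1\leq l\leq k$. Weights do occur. A smooth sextic in $\PP(1^n,2,3)$ is
$3$-Fano for $n\geq 182$, and its linear system $|H|$ has a base point.

Theorem~\ref{thm-main} fails if $\ch_3$ is only nef. The Cayley plane
$E_6/P_1$ is $2$-Fano of Picard number one, \cite{HF}, and it is covered
by lines. Here $Y$ is the spinor tenfold, with $c_1(T_Y)=8L$ and
$\ch_2(T_Y)=2L^2$. By \eqref{eq-GRR}, $\alpha_1=3L$ and $\alpha_2=0$ on
$Y$. The Cayley plane has $b_6=1$, so its third Chern character
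vanishes. But it has dimension $16$ and $b_8=2$, so it is not a weighted
complete intersection.

Theorem~\ref{thm-TL} fails if $\ch_k$ is only nef. For $e\geq 2$,
consider the classical form
$$
\sum_{0\leq i_1,\dots,i_k<e}t_1^{i_1}\cdots t_k^{i_k}\,
x_{i_1\dots i_k}^e
$$
over $\CC(t_1,\dots,t_k)$. It has no nontrivial zero. It defines a
smooth $(k-1)$-Fano hypersurface that is covered by lines and has
$\ch_k=0$.

\section{Speculation} \label{sec-spec}

We have not removed the two standing hypotheses. Does every $3$-Fano
manifold have Picard number one, and is it covered by lines? We know no
example to the contrary. Degree one is used to prevent the curves from
breaking, in Section~\ref{sec-lines} and in the removal of base points.

The case $k=2$ lies outside this method, since $2$-Fano manifolds need
not be complete intersections. For the same reason we do not settle the
question in \cite[\S5]{dJS}, whether positivity of $\ch_2$ makes the
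spaces of rational curves rationally connected. For the manifolds of
Theorem~\ref{thm-main}, it is now a question about weighted complete
intersections.

\end{document}
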